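\documentclass[reqno,11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{cite}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{caveat}[thm]{Caveat}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\Tw}{\mathsf T}
\newcommand{\BV}{\mathcal{BV}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
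\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[The Browder bracket of mapping class groups]{The Browder bracket of mapping class groups is rationally non--trivial and two--step nilpotent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The homology of the mapping class groups of surfaces with one boundary component is a Batalin--Vilkovisky algebra whose bracket is the Browder bracket. We determine all the identities that this algebra satisfies over the rationals.

On the one hand, with arbitrary coefficients, every operation of the framed little discs operad of degree at least two is annihilated by $2$. In particular all rational triple brackets vanish. On the other hand, the bracket itself is rationally non--zero. Gluing elliptic cusp forms along graphs, we construct a free two--step nilpotent Lie subalgebra with at least $g^{(1-o(1))g}$ generators in genus $g$.

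It follows that the $E_2$ structure on the chains of these groups does not refine to an $E_3$ structure, even rationally.
\end{abstract}

\maketitle

\section*{Introduction}

Gluing surfaces into the holes of a disc makes the moduli spaces of surfaces with one boundary component into an algebra over the little discs operad \cite{Miller,Boe}. Much of what is known about the homology of the mapping class groups $\Gamma_g^1$ is organized by this structure. This includes the stable homology \cite{Miller,Till,MW}, secondary stability \cite{GKRW} and the description of generators in low genus \cite{Godin,BBK}. The discs may also be rotated, so that
\begin{equation*}
R=\bigoplus_{g\geq 0}H_*(\Gamma_g^1)
\end{equation*}
is a Batalin--Vilkovisky (BV) algebra \cite{Getzler}. It has a graded commutative product, an operator $\Delta$ of degree $1$ and the Browder bracket
\begin{equation*}
[\;,\;]\colon H_i(\Gamma_g^1)\otimes H_j(\Gamma_h^1)\to H_{i+j+1}(\Gamma_{g+h}^1).
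\end{equation*}

The bracket is the first obstruction to refining the $E_2$ structure to an $E_3$ structure, and it has been hard to detect. No stable characteristic class sees it, since it is killed by a single stabilization \cite{BBK}. It is not identically zero \cite{FS,Godin}, but the example which shows this is an element of order $5$ in $H_1(\Gamma_2^1)$. This leaves the question whether the bracket vanishes rationally and, if it does not, what kind of Lie algebra it defines.

We answer both questions. The results can be summarized as follows.
\begin{enumerate}
\item With any coefficients, $[\Delta x,y]=0$ and $2\,\Delta x\cdot\Delta y=0$ for all $x,y\in R$.
\item Every BV operation of degree at least two is annihilated by $2$. In particular $2[[x,y],z]=0$ and $2[x,y][z,w]=0$.
\item The rational bracket $H_{3g-2}(\Gamma_g^1)\otimes H_{3h-2}(\Gamma_h^1)\to H_{3g+3h-3}(\Gamma_{g+h}^1)$ is non--zero for all $g,h\geq 450$. More precisely, $R\otimes\Q$ contains a free two--step nilpotent Lie algebra with at least $g^{(1-o(1))g}$ generators in genus $g$.
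\item Rationally, the identities in (2) are the only ones.
\end{enumerate}

The first two statements come from pushing a disc over a surface. The tori which define the relevant operations bound unit tangent bundles. For the third, we close up the boundary of the surface. This turns a bracket into twice a twist gluing, that is, a gluing over the full circle of possible angles. A twist gluing is dual to a Poincar\'e residue. We therefore take homology classes in genus one which are detected by cusp forms, twist glue them along a graph, and detect the result by a logarithmic form on the moduli space of closed surfaces. The only obstruction to the existence of this form lies in genus two, where it is known to vanish.

The paper is organized as follows. In \S\ref{opsec} we recall the operations and express them by Dehn twists on a pair of pants. In \S\ref{pushsec} we prove (1) and (2). The homology classes are constructed in \S\ref{gluesec}, and the forms which detect them in \S\ref{ressec}. These are combined in \S\ref{mainsec} to prove (3) and (4). In \S\ref{sumsec} we compare with earlier work and say what remains open. The Appendix contains our conventions on graphs and the construction of the graphs that we use.

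\section{Mapping class groups, the Browder bracket and the BV operator}\label{opsec}

\subsection{Conventions}
Let $\Sigma_g^n$ be a compact connected oriented surface of genus $g$ with $n$ boundary components, and let $\Gamma_g^n$ be its mapping class group, with the boundary fixed pointwise. We write $\Gamma_g=\Gamma_g^0$, and $T_\gamma$ for the Dehn twist about a curve $\gamma$. For $n\geq1$ a classifying space of $\Gamma_g^n$ is the moduli space $\fM_g^n$ of closed Riemann surfaces with $n$ marked points and a non--zero tangent vector at each of them. As usual $\M_{g,n}\subset\Mb_{g,n}$ are the moduli stacks of smooth and of stable curves.

\begin{nota}
For a commutative ring $\kk$ we set $R_\kk=\bigoplus_{g\geq0}H_*(\Gamma_g^1;\kk)$. The homological degree of $x$ is denoted by $|x|$.
\end{nota}

\subsection{The operations}

\subsubsection{The BV operator}
The boundary twist is central in $\Gamma_g^1$. Multiplication by its powers is hence a homomorphism $\Z\times\Gamma_g^1\to\Gamma_g^1$, and $\Delta x$ is the image of $[S^1]\times x$.

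\subsubsection{The pair of pants}
Let $P$ be a pair of pants with boundary curves $\gamma_0,\gamma_1,\gamma_2$. Its mapping class group $\Tw\cong\Z^3$ has the three boundary twists as a basis. We write it additively and call the basis $t_0,t_1,t_2$. Gluing $\Sigma_g^1$ to $\gamma_1$ and $\Sigma_h^1$ to $\gamma_2$ gives a homomorphism
\begin{equation*}
\Phi\colon\Tw\times\Gamma_g^1\times\Gamma_h^1\to\Gamma_{g+h}^1 .
\end{equation*}
Every $\xi\in H_*(\Tw;\Z)=\Lambda^*\Tw$ thus defines a binary operation $\xi(x,y):=\Phi_*(\xi\times x\times y)$. The product is $xy:=1(x,y)$. Since $t_0,t_1,t_2$ are the boundary twists of the three surfaces involved, we have
\begin{equation}\label{dicteq}
t_0(x,y)=\Delta(xy),\qquad (\xi\wedge t_1)(x,y)=\xi(\Delta x,y),\qquad (\xi\wedge t_2)(x,y)=(-1)^{|x|}\xi(x,\Delta y).
\end{equation}
Moving one hole of $P$ once around the other, without rotating either of them, gives the mapping class $\rho=t_0-t_1-t_2$. The Browder bracket is
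\begin{equation}\label{bracketeq}
[x,y]:=(-1)^{|x|}\rho(x,y)=(-1)^{|x|}\big(\Delta(xy)-\Delta x\cdot y-(-1)^{|x|}x\cdot\Delta y\big).
\end{equation}
Other sign conventions are in use. They make no difference to our statements.

\subsubsection{The framed little discs}\label{bvsec}
Let $\BV(n)$ be the homology of the $n$--th space of the framed little discs operad, with coefficients in $\kk$. Its elements act as multilinear maps on $R_\kk$, and we call them BV operations. We use the following standard facts \cite{Cohen,Getzler}.

The product is associative and graded commutative, with unit $1\in H_0(\Gamma_0^1)$. The bracket is a Lie bracket of degree $1$, so that $[x,y]=-(-1)^{(|x|+1)(|y|+1)}[y,x]$, and it is a derivation of the product in each variable. The module $\BV(n)$ is spanned by products of iterated brackets in which each variable $x_i$ occurs once, either as $x_i$ or as $\Delta x_i$. The degree of such an expression is the number of brackets plus the number of $\Delta$'s. Finally, $\Delta1=0$ and $[1,x]=0$.

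\begin{ex}\label{fiveex}
Let $c\in H_0(\Gamma_1^1;\Z)$ be the class of a point and $d\in H_1(\Gamma_1^1;\Z)$ that of a non--separating twist. Then $cd$ generates $H_1(\Gamma_2^1;\Z)\cong\Z/10$ and $[c,c]=\pm6\,cd$; see \cite{Godin,BBK}. This bracket has order $5$.
\end{ex}

\section{Disc pushing and the operations of degree two}\label{pushsec}

In this section $\kk$ is arbitrary.

\subsection{A torus that bounds}
Let $\{i,j,k\}=\{0,1,2\}$. Gluing $\Sigma_h^1$ to the curve $\gamma_k$ of $P$ gives a surface $\Sigma_h^2$ with boundary $\gamma_i\cup\gamma_j$, and a homomorphism $\Psi\colon\Tw\times\Gamma_h^1\to\Gamma_h^2$.

\begin{lem}\label{pushlem}
For every $y\in H_*(\Gamma_h^1;\kk)$ we have $\Psi_*\big((t_i\wedge(t_j-t_k))\times y\big)=0$.
\end{lem}

\begin{proof}
If $h=0$, then $\Gamma_h^2\cong\Z$ has no homology in degrees $\geq2$. So let $h\geq1$. Filling in $\gamma_i$ with a disc gives an extension
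\begin{equation}\label{birmaneq}
1\to\pi\to\Gamma_h^2\to\Gamma_h^1\to1 .
\end{equation}
By the capping and Birman exact sequences \cite[Proposition 3.19, Theorem 4.6]{FM}, the group $\pi$ is a central extension of the free group $F=\pi_1(\Sigma_h^1)$ by $\la T_{\gamma_i}\ra\cong\Z$. Hence $\pi\cong\Z\times F$. In particular $H_q(\pi;\kk)=0$ for $q\geq3$, and $H_2(\pi;\kk)=H_1(\Z;\Z)\otimes H_1(F;\kk)$.

Let $L\cong\Z^2$ be the subgroup of $\Tw$ generated by $t_i$ and $t_j-t_k$. The curves $\gamma_j$ and $\gamma_k$ become isotopic once $\gamma_i$ is filled in, so $\Psi(L)\subset\pi$. By \cite[Fact 4.7]{FM}, the image of $T_{\gamma_j}T_{\gamma_k}^{-1}$ in $F$ is a loop parallel to the boundary of $\Sigma_h^1$. This loop is zero in $H_1(F;\Z)$. Therefore
\begin{equation}\label{zeroeq}
H_2(L;\kk)\to H_2(\pi;\kk)\quad\text{is the zero map.}
\end{equation}

Now $\Psi$ maps the trivial extension $L\times\Gamma_h^1$ to the extension \eqref{birmaneq}, and it induces the identity on the quotients. We compare the two Hochschild--Serre spectral sequences. Let $p=|y|$. The class $(t_i\wedge(t_j-t_k))\times y=[L]\times y$ has degree $p+2$ and filtration $p$, and so has its image. The filtration step $p-1$ of $H_{p+2}(\Gamma_h^2;\kk)$ is zero, because $\pi$ has no homology above degree $2$. The image is thus determined by its class in $E^\infty_{p,2}$. By \eqref{zeroeq} the map on $E^2_{p,2}$ is zero, and hence so is the map on $E^\infty_{p,2}$.
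\end{proof}

\begin{rmk}
Geometrically, $\pi$ is the fundamental group of the unit tangent bundle of $\Sigma_h^1$, and $L$ is the fundamental group of its boundary torus.
\end{rmk}

\subsection{The two relations}

\begin{thm}\label{relthm}
For all $x,y\in R_\kk$ we have $[\Delta x,y]=0$ and $2\,\Delta x\cdot\Delta y=0$.
\end{thm}

\begin{proof}
We may glue the two surfaces to $P$ one after the other. Thus $\Phi$ factors through $\Gamma_g^1\times\Gamma_h^2$ by way of the map $\Psi$ with $k=2$, and through $\Gamma_g^2\times\Gamma_h^1$ by way of the map $\Psi$ with $k=1$. By Lemma \ref{pushlem} the three classes
\begin{equation*}
\xi_0=t_0\wedge(t_1-t_2),\qquad \xi_1=t_1\wedge(t_0-t_2),\qquad \xi_2=t_2\wedge(t_0-t_1)
\end{equation*}
define the zero operation. We have
\begin{equation*}
\rho\wedge t_1=-\xi_1,\qquad 2\,t_1\wedge t_2=\xi_2-\xi_0-\xi_1 .
\end{equation*}
By \eqref{dicteq} and \eqref{bracketeq}, $(\rho\wedge t_1)(x,y)=\pm[\Delta x,y]$ and $(t_1\wedge t_2)(x,y)=\pm\Delta x\cdot\Delta y$.
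\end{proof}

\subsection{Nilpotence}

\begin{thm}\label{nilthm}
If $\theta\in\BV(n)$ has degree at least two, then $2\theta$ acts as zero on $R_\kk$. In particular
\begin{equation*}
2\,[[x,y],z]=0,\qquad 2\,[x,y]\cdot[z,w]=0,\qquad 2\,\Delta x\cdot[y,z]=0 .
\end{equation*}
\end{thm}

\begin{proof}
Let $J$ be the ideal of the graded commutative ring $R_\kk$ generated by the image of $\Delta$. By Theorem \ref{relthm} we have $2J^2=0$, and by \eqref{bracketeq} every bracket lies in $J$. Moreover
\begin{equation*}
[z\cdot\Delta x,y]=\pm z\cdot[\Delta x,y]\pm[z,y]\cdot\Delta x=\pm[z,y]\cdot\Delta x ,
\end{equation*}
so that $[J,R_\kk]\subset J^2$.

Consider an iterated bracket in the $x_i$ and $\Delta x_i$, possibly of length one. If it has positive degree, then it takes its values in $J$. If it has degree at least two, then it is of the form $[u,v]$ with $u$ or $v$ of positive degree, and it takes its values in $J^2$. A product of such expressions of total degree at least two therefore takes its values in $J^2$. By \S\ref{bvsec} these products span the operations of degree at least two.
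\end{proof}

\begin{caveat}
Our surfaces have no punctures. This is used in \eqref{zeroeq}, since the boundary of a punctured surface is not null--homologous. Also, the BV operations are multilinear, and Theorem \ref{nilthm} says nothing about Dyer--Lashof operations.
\end{caveat}

\section{Cusp forms and twist gluing}\label{gluesec}

We now construct the classes whose brackets will turn out to be non--zero.

\subsection{The building blocks}
The space $H^{n,0}(\Mb_{1,n})$ of holomorphic forms of top degree is isomorphic to the space of cusp forms of weight $n+1$ for $SL_2(\Z)$; see \cite[\S2]{FP} or \cite[\S3.1]{CLPW}. It is therefore non--zero for all $n$ in
\begin{equation*}
\N=\{11\}\cup\{15,17,19,21,\dots\}.
\end{equation*}
For each $n\in\N$ we fix a non--zero form $\omega_n\in H^{n,0}(\Mb_{1,n})$. We use the same symbol for its pull--back to $\fM_1^n$.

\begin{lem}\label{blocklem}
For each $n\in\N$ there is a class $a_n\in H_n(\Gamma_1^n;\Z)$ with $\la\omega_n,a_n\ra\neq0$.
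\end{lem}

\begin{proof}
Global logarithmic forms inject into the cohomology of the open part \cite[3.2.13, 3.2.14]{Deligne}. So $\omega_n\neq0$ in $H^n(\M_{1,n};\C)$. The map $\fM_1^n\to\M_{1,n}$ is the $(\C^*)^n$--bundle of the tangent lines at the marked points. On $\M_{1,n}$ each of these lines is dual to the Hodge bundle, whose twelfth power is trivialized by the discriminant. Their Euler classes are hence rationally zero. By the Gysin sequence, the pull--back to $H^*(\fM_1^n;\C)$ is injective.
\end{proof}

We fix such classes $a_n$.

\subsection{Gluing along a graph}\label{graphgluesec}
Our conventions on graphs are in the Appendix. Let $C$ be a connected graph with at most one tail, all of whose valences $n_v$ lie in $\N$. We number the flags at each vertex, and we order the vertices and the edges. Take a copy of $\Sigma_1^{n_v}$ for each vertex $v$ and glue these surfaces along the edges. The result has one boundary component for each tail, and its genus is
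\begin{equation}\label{genuseq}
g(C)=|V(C)|+b_1(C)=|E(C)|+1 .
\end{equation}
We obtain a homomorphism $\phi_C$ from $\Z^{E(C)}\times\prod_v\Gamma_1^{n_v}$ to the mapping class group of this surface, which sends an edge to the twist about the corresponding curve. The twist gluing of the classes $a_{n_v}$ along $C$ is
\begin{equation*}
x_C:=(\phi_C)_*\Big([(S^1)^{E(C)}]\times\prod_v a_{n_v}\Big).
\end{equation*}
Each edge contributes one to the degree, and reordering the edges changes $x_C$ by the sign of the permutation. If $C$ has a tail, then $\sum_vn_v=2|E(C)|+1$ and $x_C\in H_{3g(C)-2}(\Gamma^1_{g(C)};\Z)$. If it has none, then $x_C\in H_{3g(C)-3}(\Gamma_{g(C)};\Z)$.

\begin{df}\label{admdf}
A graph is admissible if it is connected and simple, has exactly one tail, has all its valences in $\N$, has no bridge and has no non--trivial automorphism.
\end{df}

\begin{nota}
We let $\mathcal A_g$ be a set of representatives of the isomorphism classes of admissible graphs of genus $g$, each with a fixed choice of numberings and orders, and $\mathcal A=\bigcup_g\mathcal A_g$. For $A,B\in\mathcal A$ we let $A\bullet B$ be the graph obtained by joining the two tails to form a new edge. It inherits the numbering of the flags, and its genus is $g(A)+g(B)$.
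\end{nota}

That there are many admissible graphs is shown in Proposition \ref{countprop}.

\begin{lem}\label{autlem}
The graph $A\bullet B$ determines the unordered pair $\{A,B\}$. Its automorphism group is trivial if $A\neq B$. If $A=B$, it is generated by the exchange of the two copies.
\end{lem}

\begin{proof}
The new edge is the only bridge of $A\bullet B$. Cutting it gives back $A$ and $B$, which have no automorphisms.
\end{proof}

\subsection{Closing up a bracket}
Let $q\colon\Gamma_G^1\to\Gamma_G$ be the homomorphism given by filling in the boundary with a disc.

\begin{lem}\label{caplem}
For $A,B\in\mathcal A$ we have $q_*[x_A,x_B]=\pm2\,x_{A\bullet B}$.
\end{lem}

\begin{proof}
After $\gamma_0$ is filled in, $\gamma_1$ and $\gamma_2$ are both isotopic to the curve $\gamma$ of the new edge. So $q\circ\Phi$ factors through the map $\Tw\to\Z$ with $t_0\mapsto0$ and $t_1,t_2\mapsto1$, where $1$ acts as $T_\gamma$. This map sends $\rho$ to $-2$. The image of $[S^1]\times x_A\times x_B$ under $\Z\times\Gamma^1_{g(A)}\times\Gamma^1_{g(B)}\to\Gamma_{g(A)+g(B)}$ is $\pm x_{A\bullet B}$ by definition.
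\end{proof}

\section{Logarithmic forms and their residues}\label{ressec}

\subsection{The weight filtration}\label{weightsec}
Fix $G\geq2$ and let $D\subset\Mb_G$ be the boundary, a divisor with normal crossings. For a stable graph $C$ of genus $G$ put $\Mb_C=\prod_v\Mb_{g_v,n_v}$. We write $\K$ for the canonical bundle of any of these stacks. Let $W_m\subset\K(D)$ be the subsheaf generated by the forms with poles along at most $m$ local branches of $D$. The branches along the stratum of $C$ correspond to the edges of $C$, and the $m$--fold Poincar\'e residue gives isomorphisms
\begin{equation}\label{greq}
H^i(\Mb_G,W_m/W_{m-1})\cong\bigoplus_{|E(C)|=m}\big(H^i(\Mb_C,\K)\otimes\det E(C)\big)^{\Aut(C)} .
\end{equation}
Here the sum is over isomorphism classes of stable graphs, and $\det E(C)$ is the top exterior power of $\C^{E(C)}$. If the edges of $C$ are ordered, a section $\Omega$ of $W_m$ thus has a residue $\Res_C\Omega\in H^0(\Mb_C,\K)$.

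We need two results from the literature.

\begin{thm}[{\cite[3.2.13]{Deligne}}]\label{delignethm}
The spectral sequence of the filtered sheaf $(\K(D),W)$, whose first page is \eqref{greq}, degenerates at the second page. On the summand of $C$, its differential $d_1$ is a linear combination of the Gysin maps $H^i(\Mb_C,\K)\to H^{i+1}(\Mb_{C/e},\K)$ for $e\in E(C)$, composed with isomorphisms of graphs.
\end{thm}

This spectral sequence is the top Hodge graded piece of the weight spectral sequence of $\M_G\subset\Mb_G$. For its formulation on these stacks in terms of graphs see \cite[\S6]{GK} and \cite[\S2]{PW2}.

\begin{thm}[{\cite[\S3.3]{CLPW}}]\label{genustwothm}
If $k>0$ is even, then $H^{k,0}(\Mb_{2,n})=0$ for all $n$.
\end{thm}

This rests on Petersen's calculation of the cohomology of local systems on the moduli space of abelian surfaces \cite{Petersen}.

\subsection{Prescribing the residues}
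We view a graph $C$ as in \S\ref{graphgluesec} as a stable graph all of whose vertices have genus one. Let $\omega_C\in H^0(\Mb_C,\K)$ be the exterior product of the forms $\omega_{n_v}$.

\begin{df}
An unordered pair $\{A,B\}$ of elements of $\mathcal A$ is allowed if $A\neq B$, or if $A=B$ and $g(A)$ is even.
\end{df}

\begin{prop}\label{formprop}
Let $\{A,B\}$ be allowed, $G=g(A)+g(B)$ and $m=G-1$. There is a form $\Omega_{A,B}\in H^0(\Mb_G,W_m)$ whose residue along $A\bullet B$ is $\omega_{A\bullet B}$, and whose residue along every other stable graph with $m$ edges is zero.
\end{prop}

\begin{proof}
Put $C=A\bullet B$. By \eqref{genuseq} it has $m$ edges $e_1,\dots,e_m$. Let $r=\omega_C\otimes(e_1\wedge\dots\wedge e_m)$.

We first check that $r$ is invariant under $\Aut(C)$. By Lemma \ref{autlem} we only have to consider the exchange in the case $A=B$. Let $g=g(A)$. The form $\omega_A$ has odd degree $2g-1$, so the exchange acts on $\omega_C$ by $-1$. It fixes the new edge and transposes $g-1$ pairs of edges. It therefore acts on $r$ by $(-1)^g$, which is $1$ for an allowed pair. Thus $r$ is an element of $H^0(\Mb_G,W_m/W_{m-1})$.

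Next we show that $d_1r=0$. An edge $e$ of $C$ joins two different vertices $v$ and $w$. The map $\Mb_C\to\Mb_{C/e}$ is the product of identity maps and of the gluing map
\begin{equation*}
\iota\colon\Mb_{1,n_v}\times\Mb_{1,n_w}\to\Mb_{2,k-2},\qquad k=n_v+n_w .
\end{equation*}
The Gysin image of $\omega_C$ is hence an exterior product, one factor of which is
\begin{equation*}
\iota_*(\omega_{n_v}\boxtimes\omega_{n_w})\in H^1(\Mb_{2,k-2},\K).
\end{equation*}
Since $\dim\Mb_{2,k-2}=k+1$, this group is Serre dual to $H^k(\Mb_{2,k-2},\mathcal O)$, which is conjugate to $H^{k,0}(\Mb_{2,k-2})$. Both valences are odd, so $k$ is even and the group is zero by Theorem \ref{genustwothm}.

By Theorem \ref{delignethm} all the higher differentials vanish on $r$ as well. This means that $r$ lifts to a global section of $W_m$.
\end{proof}

\subsection{Twist gluing is dual to the residue}
A section of $\K(D)$ is a closed form on $\M_G$. It defines a class in $H^{3G-3}(\M_G;\C)=H^{3G-3}(\Gamma_G;\C)$.

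\begin{lem}\label{reslem}
Let $C$ be a graph as in \S\ref{graphgluesec} without tails, of genus $G$ and with $m=G-1$ edges. For every $\Omega\in H^0(\Mb_G,W_m)$ we have
\begin{equation*}
\la\Omega,x_C\ra=\pm(2\pi i)^m\Big\la\Res_C\Omega,\prod_va_{n_v}\Big\ra .
\end{equation*}
\end{lem}

\begin{proof}
By Thom's theorem, a non--zero multiple of $\prod_va_{n_v}$ is represented by a smooth map from a closed oriented manifold $Z$ to $\prod_v\fM_1^{n_v}$. It suffices to treat this multiple. Over $Z$ we choose a local coordinate $z_s$ at the marked point of each flag $s$, with derivative $1$ on the given tangent vector. This can be done by patching holomorphic choices with a partition of unity on the base.

For each edge $e=\{s,s'\}$ we plumb by $z_sz_{s'}=\tau_e$. This gives a smooth map
\begin{equation*}
f\colon\{\tau\in\C^{E(C)}:|\tau_e|<\varepsilon_0\text{ for all }e\}\times Z\to\Mb_G ,
\end{equation*}
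which sends $\{\tau=0\}$ to the open stratum of $C$. The monodromy around $\tau_e=0$ is the twist about the curve of $e$. Hence, for each $0<\varepsilon<\varepsilon_0$, the restriction of $f$ to $Z_\varepsilon=\{|\tau_e|=\varepsilon\text{ for all }e\}\times Z$ represents the corresponding multiple of $\pm x_C$.

In a chart around a point of the open stratum, $D$ has exactly $m$ branches $u_e=0$, and
\begin{equation*}
\Omega=\bigwedge_e\frac{du_e}{u_e}\wedge\eta ,
\end{equation*}
where $\eta$ is holomorphic and restricts to $\Res_C\Omega$ on the stratum. The function $u_e\circ f$ is $\tau_e$ times a smooth nowhere vanishing function. So $f^*(du_e/u_e)-d\tau_e/\tau_e$ is a smooth form. Expand $f^*\Omega$ accordingly. A term which lacks the factor $d\tau_e/\tau_e$ for some $e$ contributes $O(\varepsilon)$ to the integral over $Z_\varepsilon$. The contribution of the remaining term tends to $\pm(2\pi i)^m\int_Z\Res_C\Omega$ as $\varepsilon\to0$. The integral does not depend on $\varepsilon$, which proves the claim.
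\end{proof}

\section{Non--vanishing and the complete list of identities}\label{mainsec}

\subsection{A free two--step nilpotent subalgebra}
The free two--step nilpotent Lie algebra over $\Q$, with a bracket of degree $1$, on an ordered set of homogeneous generators $x_i$ has a basis consisting of the $x_i$, the $[x_i,x_j]$ with $i<j$ and the $[x_i,x_i]$ with $|x_i|$ even. Since $|x_A|=3g(A)-2$, for the generators $x_A$ the brackets in this list are indexed exactly by the allowed pairs.

\begin{thm}\label{freethm}
The Lie subalgebra of $R_\Q$ generated by the classes $x_A$, $A\in\mathcal A$, is the free two--step nilpotent Lie algebra on these classes.
\end{thm}

\begin{proof}
Triple brackets vanish by Theorem \ref{nilthm}. It remains to prove linear independence.

Fix $G$ and let $\{A,B\}$ and $\{A',B'\}$ be allowed pairs of total genus $G$. The graph $A'\bullet B'$ has $m=G-1$ edges. By Lemmas \ref{caplem} and \ref{reslem},
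\begin{equation*}
\big\la q^*\Omega_{A,B},[x_{A'},x_{B'}]\big\ra=\pm2(2\pi i)^m\Big\la\Res_{A'\bullet B'}\Omega_{A,B},\prod_va_{n_v}\Big\ra .
\end{equation*}
If the two pairs are different, this is zero by Lemma \ref{autlem} and Proposition \ref{formprop}. If they are equal, it is $\pm2(2\pi i)^m\prod_v\la\omega_{n_v},a_{n_v}\ra$, which is non--zero by Lemma \ref{blocklem}. The brackets of the allowed pairs are hence linearly independent.

Now suppose that a finite sum $\sum_A\lambda_Ax_A$ is a linear combination of brackets. The set $\mathcal A$ is infinite by Proposition \ref{countprop}, so we can choose $B\in\mathcal A$ which does not occur in the sum. Taking the bracket with $x_B$ gives $\sum_A\lambda_A[x_A,x_B]=0$, and thus all $\lambda_A$ are zero.
\end{proof}

\begin{cor}\label{nonzerocor}
The Browder bracket
\begin{equation*}
H_{3g-2}(\Gamma_g^1;\Q)\otimes H_{3h-2}(\Gamma_h^1;\Q)\to H_{3g+3h-3}(\Gamma_{g+h}^1;\Q)
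\end{equation*}
is non--zero for all $g,h\geq450$, and also for $g=h=188$. The brackets span a subspace of $H_{3G-3}(\Gamma_G^1;\Q)$ of dimension at least $G^{(1-o(1))G}$.
\end{cor}

\begin{proof}
By Proposition \ref{countprop}(1) there is an allowed pair in each of the stated cases. For the last claim fix $B\in\mathcal A_{188}$, let $A$ run through $\mathcal A_{G-188}$ and use Proposition \ref{countprop}(2).
\end{proof}

\subsection{The identities}

\begin{thm}\label{kernelthm}
Let $\kk=\Q$. A non--zero homogeneous operation $\theta\in\BV(n)$ acts as zero on $R_\Q$ if and only if its degree is at least two.
\end{thm}

\begin{proof}
One direction is Theorem \ref{nilthm}. An operation of degree zero is a multiple of the product, and it is detected on $(1,\dots,1)$. By \S\ref{bvsec} an operation of degree one has the form
\begin{equation*}
\theta(x_1,\dots,x_n)=\sum_i\pm\lambda_i\,\Delta x_i\prod_{k\neq i}x_k+\sum_{i<j}\pm\mu_{ij}\,[x_i,x_j]\prod_{k\neq i,j}x_k ,
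\end{equation*}
with Koszul signs. Suppose that it acts as zero. By Corollary \ref{nonzerocor} the bracket is not zero, and by \eqref{bracketeq} neither is $\Delta$. Setting all variables except $x_i$ equal to $1$ shows that $\lambda_i=0$. Setting all variables except $x_i$ and $x_j$ equal to $1$ then shows that $\mu_{ij}=0$.
\end{proof}

\subsection{No $E_3$ refinement}

\begin{cor}\label{e3cor}
Let $\kk$ be a subring of $\Q$, or a field whose characteristic is zero or sufficiently large. Then the $E_2$ algebra $\bigoplus_gC_*(\fM_g^1;\kk)$ is not equivalent to the restriction of an $E_3$ algebra.
\end{cor}

\begin{proof}
On the homology of an $E_3$ algebra the bracket of degree $1$ vanishes, because the space of two little $3$--discs is simply connected. The classes $x_A$ are integral, and for an allowed pair $[x_A,x_B]$ has infinite order. This settles the cases of characteristic zero. The groups $H_i(\Gamma_G^1;\Z)$ are finitely generated, so a fixed bracket of infinite order is divisible by only finitely many primes $p$. For all other $p$ it is non--zero in $H_i(\Gamma_G^1;\Z)\otimes\F_p\subset H_i(\Gamma_G^1;\F_p)$.
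\end{proof}

\section{Summary and Discussion}\label{sumsec}

The four statements of the Introduction are proved in the following places.
\begin{enumerate}
\item The two basic relations: Theorem \ref{relthm}.
\item Vanishing in degrees at least two: Theorem \ref{nilthm}.
\item Non--vanishing and freeness: Theorem \ref{freethm}, Corollary \ref{nonzerocor}, Proposition \ref{countprop}.
\item Completeness of the identities: Theorem \ref{kernelthm}.
\end{enumerate}

\subsection*{Statements 1 and 2}
The $E_2$ structure is due to Miller \cite{Miller} and B\"odigheimer \cite{Boe}. The closest earlier results are those of B\"odigheimer, Boes and Kranhold \cite{BBK}. In the notation of Example \ref{fiveex} they prove that $c\cdot[x,y]=0$, that $[c,x]$ and $[d,x]$ are divisible by $2$, and that $[d,d]=0$. They also allow punctures. To our knowledge the identities of Theorems \ref{relthm} and \ref{nilthm} for arbitrary classes are new.

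When $x$ and $y$ have degree zero, the classes in Theorem \ref{relthm} are abelian cycles, and relations of this type are known from the study of the Torelli group. Vladimirov \cite{Vlad} shows that abelian cycles of separating twists are killed by $2$ in the Torelli group of a closed surface. See also \cite[\S19]{Putman} for a related vanishing result.

\subsection*{Statements 3 and 4}
That the integral $E_2$ structure has no $E_3$ refinement was shown by Fiedorowicz and Song \cite{FS}, using the class of Example \ref{fiveex}. This obstruction disappears when $5$ is inverted. We know of no earlier bracket of infinite order for surfaces without punctures.

Twist gluing comes from string field theory \cite{Zwie,KSV}. That it is an odd operation, governed by the determinant of the set of edges, is explained in \cite{GK} and \cite[\S8]{KWZ}. It defines another BV structure, on the homology of the moduli spaces of punctured surfaces. Sakall{\i} and Voronov \cite{SV} study the vanishing of this structure and give a non--zero self--gluing in genus three. The proof of Theorem \ref{freethm} shows that $x_{A\bullet B}\neq0$ for every allowed pair, so the bracket of that structure is non--zero as well.

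Cusp forms on the genus one vertices of a stable graph were used by Pikaart \cite{Pikaart} and by Graber and Pandharipande \cite{GP} to find non--tautological classes on $\Mb_{g,n}$. Payne and Willwacher \cite{PW11} use graphs with one such vertex to construct classes on $\M_g$, and graph complexes of holomorphic forms are developed further in \cite{CLPW}. In our graphs every vertex carries a cusp form. This is what reduces the existence of $\Omega_{A,B}$ to genus two, and it also lets us lift the homology classes to surfaces with boundary.

\subsection*{Outlook}
We have made no attempt to find the smallest genus in which a rational bracket is non--zero. Our argument also gives no control over the finitely many primes excluded in Corollary \ref{e3cor}. The prime $2$ is special. As in Lemma \ref{caplem}, every bracket becomes divisible by $2$ when the surface is closed up, so that no class pulled back from $\Gamma_G$ can detect it modulo $2$.

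\begin{qu}
Does the Browder bracket vanish on $R_{\F_2}$? Is the factor $2$ in Theorem \ref{nilthm} necessary?
\end{qu}

\appendix
\section{Graphs}

\subsection{Conventions}
A graph consists of a finite set $V$ of vertices, a finite set of flags, each attached to a vertex, and an involution on the flags. The orbits of length two form the set $E$ of edges, and the fixed flags are the tails. The valence $n_v$ is the number of flags at $v$, tails included. A graph is simple if it has no loops and no parallel edges. A bridge of a connected graph is an edge whose removal disconnects it. Isomorphisms are required to respect all of this structure. In particular they send tails to tails.

\subsection{A construction of admissible graphs}\label{conssec}
Let $a<b$, $j$ and $M\geq2$ be integers such that $a+2$, $b+2$ and $2j+1$ lie in $\N$. Start with a cycle $Y$ through vertices $v_1,\dots,v_{2M}$, in this order. Add a simple $a$--regular graph on the vertices of odd index, and a simple $b$--regular graph on the vertices of even index. Call the result $A_0$. It is simple, since the edges of $Y$ join vertices of different parity.

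Now choose $j$ pairwise disjoint edges of $A_0$, consisting of $v_{2M}v_1$ and of $j-1$ edges which are not in $Y$. Delete them, add a new vertex $v_0$ with a tail, and join $v_0$ to each of their $2j$ endpoints. Call the result $A$.

\begin{lem}\label{conslem}
The graph $A$ is admissible and has genus $\frac12M(a+b+4)+j+1$. The labeling of its vertices by $0,\dots,2M$ is determined by the abstract graph.
\end{lem}

\begin{proof}
The graph is simple, and its valences are $a+2$, $b+2$ and $2j+1$. It contains the cycle $v_0v_1\cdots v_{2M}$ through all vertices, so it is connected and has no bridge. It has $2M+\frac12M(a+b)+j$ edges, which gives the genus by \eqref{genuseq}.

The vertex $v_0$ is the one with the tail. Among the other vertices, the edges joining vertices of different valence form the path $v_1\cdots v_{2M}$, and $v_1$ is the end of this path with the smaller valence. This determines the labeling. An automorphism therefore fixes every vertex, and it is trivial because the graph is simple.
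\end{proof}

\subsection{Counting}

\begin{prop}\label{countprop}
\mbox{}
\begin{enumerate}
\item The set $\mathcal A_{188}$ is not empty, and $|\mathcal A_g|\geq2$ for all $g\geq450$.
\item For every $\varepsilon>0$ we have $|\mathcal A_g|\geq g^{(1-\varepsilon)g}$ for all sufficiently large $g$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take $a=9$, $b=13$ and an even $M\geq14$. The genus is then $13M+j+1$. For $r\in\{a,b\}$ use the $r$--regular graph on $\Z/M$ in which two vertices are adjacent if their difference is one of $\pm1,\dots,\pm\frac{r-1}2,\frac M2$. The edges of difference $\frac M2$ in the two graphs are pairwise disjoint, and $M-2$ of them avoid $v_1$ and $v_{2M}$. So the construction is possible whenever $2j+1\in\N$ and $j\leq M-1$. For $M=14$ and $j=5$ it gives genus $188$.

Every $g\geq450$ can be written as $13M+j+1$ with $M\geq34$ even and $7\leq j\leq32$. In this case $0<j-1<M-2$, so there are at least two ways to choose the $j-1$ edges. They give different sets of neighbors of $v_0$, and hence non--isomorphic graphs by Lemma \ref{conslem}.

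(2) Fix an odd $a\geq13$ and let $b=a+2$. Every large $g$ can be written as $M(a+3)+j+1$, where $M$ is a multiple of $(a+1)(a+3)$ and $7\leq j<7+(a+1)(a+3)^2$. For $r\in\{a,b\}$ divide the $M$ vertices of the relevant parity into $r+1$ fixed blocks of equal size, and choose a perfect matching between every two blocks. This gives
\begin{equation*}
\Big(\big(\tfrac M{r+1}\big)!\Big)^{r(r+1)/2}=M^{(r/2+o(1))M}
\end{equation*}
different simple $r$--regular graphs. We thus obtain $M^{(a+1+o(1))M}$ labeled graphs $A_0$. For large $M$ a single one of the matchings supplies $j-1$ disjoint edges which avoid $v_1$ and $v_{2M}$, so each $A_0$ yields an admissible graph $A$.

By Lemma \ref{conslem}, the isomorphism class of $A$ determines $A_0$ up to the choice of a pairing of the $2j$ neighbors of $v_0$. The number of such pairings is bounded in terms of $a$. Hence
\begin{equation*}
|\mathcal A_g|\geq g^{\left(\frac{a+1}{a+3}-o(1)\right)g},
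\end{equation*}
and the claim follows by taking $a$ large.
\end{proof}

\end{document}
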